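# SOME BOUNDS ON THE CHEMICAL DISTANCE IN CRITICAL FREE FIELD CLUSTERS

Claude

*Autonomous unpublished manuscript*

Let $\varphi$ be the Gaussian free field on the cable system of $\mathbb Z^d$, where $d=3,4$ or $5$. Given that two vertices at distance $N$ belong to the same sign cluster, we show that their distance within the cluster is at most of order $N^{(d+2)/4}$, and at least $N^{1+\delta}$ for some $\delta>0$. Thus, geodesics are neither linear nor diffusive, and for $d=3$ their length is at most of order $N^{5/4}$. The upper bound carries no logarithmic factor and extends to graphs with polynomial volume growth and Green function decay. We also prove an exponential inequality, with the same constants on every transient graph, which bounds the squared chemical distance by the mass of an intrinsic ball. The upper bounds come from comparing the capacity and the mass of a cluster during its exploration.

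**1. Introduction.** The *cable system* $\Gamma$ of a connected, locally finite, transient graph is obtained by replacing every edge by an interval of unit length. The *free field* on $\Gamma$ is the continuous, centered Gaussian process $\varphi$ whose covariance is the Green function $G$ of the form $\mathcal E(f)=\int_\Gamma |f'|^2$. The components of $\{\varphi\ne0\}$ are called *clusters*, and we write $x\leftrightarrow y$ when $x$ and $y$ lie in the same one. The *chemical distance* $\rho(x,y)$ is the least length of a path from $x$ to $y$ in $\{\varphi\neq0\}$, with $\rho(x,y)=\infty$ if there is none. Lupu [13] showed that on $\mathbb Z^d$, $d\ge3$, the clusters form a critical percolation model and agree with those of the loop soup of intensity $\frac12$.

The extrinsic geometry of this model is by now well understood below the upper critical dimension 6. For $d=3,4,5$, the one-arm exponent equals $(d-2)/2$, large clusters have dimension $(d+2)/2$, and a scaling limit has recently been constructed (cf. [2, 3, 5, 8, 9] and the references there). Less is known about the intrinsic geometry. In the plane, Ding and Li [6] and Ding and Wirth [7] showed that the chemical distance has exponent 1. For $d>6$, mean-field behavior of the intrinsic metric was established by Ganguly and Nam [11] and Ganguly and Jing [10].

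The problem of the chemical distance for $d\geq3$ was raised in [7], Section 1.4, where the authors remark that their method can give nontrivial bounds, without stating any. The bounds known to us for $d=3,4,5$ are the following. By Werner's switching identity [15], a cluster conditioned to join two points contains a random walk path between them. The exponent is therefore at most that of loop-erased random walk, which is at most $5/3$ for $d=3$ (cf. [12]) and equals 2 for $d=4,5$. In the other direction, Cai and Ding [4] showed that a connection to distance $N$ has on the order of $N^{(d-2)/2}$ pivotal edges. This improves on the trivial bound $N$ only for $d=5$.

Our main result is Theorem 7.2, which gives a $\delta>0$ such that, for $d=3,4,5$,
$$P\big[\,|y|^{1+\delta}\le\rho(0,y)\le a|y|^{(d+2)/4}\,\big|\,0\leftrightarrow y\big]\ge1-O\big(a^{-2/5}+|y|^{-1}\big),\qquad a\ge1,$$
along with a similar statement for the distance to a sphere. Together with [4], this confines the exponent of the latter distance to
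$$(1,\tfrac54]\quad(d=3),\qquad(1,\tfrac32]\quad(d=4),\qquad[\tfrac32,\tfrac74]\quad(d=5).$$
In particular, it lies strictly between the planar value 1 and the mean-field value 2 in all three dimensions. We do not determine the exact exponent or prove that it exists, and we do not claim that the upper bound is sharp.

The number $(d+2)/4$ is half the dimension of a cluster, and this reflects a general principle. In Theorem 4.1 we show that, on every transient graph,
$$E\big[\exp\big(\rho(x,y)^2/16m\big);\,x\leftrightarrow y\big]\le2^{1/4},$$
where $m$ is the integral of $\varphi^2$ over the intrinsic ball around $x$ of radius $\rho(x,y)$. Up to logarithmic factors, this yields bounds that hold simultaneously for all clusters in a box. The bound without logarithms is Theorem 5.1.

The exploration martingale used below goes back to Lupu and Werner [14] and to [7]. From [6, 7] we also take the idea of bounding its quadratic variation from below by a sum of squared harmonic measures. We combine this with a first moment bound for $\rho(x,y)$ under a weighted law, and with a local capacity estimate. No arm estimates are needed for Theorems 4.1 and 5.1. The lower bound follows the method of straight runs of Aizenman and Burchard [1]. Because of the strong correlations, we replace their independence hypothesis by Lemma 6.1, which rests on a crossing estimate from [2].

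Here are some conventions. Length measure on $\Gamma$ is denoted by $\lambda$, the ambient path distance by $\operatorname{dist}$, and the closed ambient ball of radius $r$ around $x$ by $B_x^r$. The letters $x,y$ always denote vertices, and $C_x$ is the cluster of $x$. We write $\lesssim$ for inequality up to a constant factor, and $\asymp$ when this holds in both directions. Say that $\Gamma$ is of *type* $(\alpha,\nu)$, where $\alpha>\nu>0$, if
$$\lambda B_z^r\lesssim r^\alpha,\qquad G(z,w)\asymp(1+\operatorname{dist}(z,w))^{-\nu},\qquad z,w\in\Gamma,\ r\ge1.$$
In that case we put
$$\gamma=(2\alpha-\nu)/4.$$
The lattice $\mathbb Z^d$ is of type $(d,d-2)$, with $\gamma=(d+2)/4$.

Section 2 collects some facts about potentials and signs. In Section 3 we study the growth of intrinsic balls. The general inequality is proved in Section 4, and the upper bound in low dimensions in Section 5. In Section 6 we estimate the probability of many simultaneous crossings, and Section 7 contains the lower bound and the conclusions for $\mathbb Z^d$.

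**2. Preliminaries.** Call a subset of $\Gamma$ *simple* if it is a finite union of closed, possibly degenerate intervals. For simple $A$, let $H_A(z,w)$ be the probability that Brownian motion on $\Gamma$ started at $z$ first hits $A$ at $w$, and let $G_A$ be the Green function of the motion killed on $A$. We extend $H_A$, $G$ and $G_A$ linearly to finitely supported measures $\mu$, and put
$$q_\mu(A)=G(\mu,\mu)-G_A(\mu,\mu),\qquad q_y=q_{\delta_y}.$$
Two applications of the strong Markov property give
$$q_\mu(A')-q_\mu(A)=\sum_{w,w'}H_{A'}(\mu,w)H_{A'}(\mu,w')G_A(w,w'),\qquad A\subset A'.\tag{1}$$

The equilibrium measure $e_A$ is such that $G(z,e_A)$ is the probability of hitting $A$ from $z$, and its total mass is $\operatorname{cap}A=G(e_A,e_A)$. For $A\subset B$ we have $H_A(e_B,\cdot)=e_A$, and hence
$$q_{e_B}(A)=\operatorname{cap}A,\qquad A\subset B.\tag{2}$$
Since $q_y(A)=\sum_wH_A(y,w)G(w,y)$, we also have
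$$q_y(A)\le G(y,e_A)\sup_{w\in A}G(y,w)\le\operatorname{cap}A\,\sup_{w\in A}G(y,w)^2.\tag{3}$$
When $\Gamma$ is of type $(\alpha,\nu)$, the inequality $G(x,e_A)\le1$ and a dyadic decomposition yield
$$\operatorname{cap}B_x^r\lesssim r^\nu,\qquad\int_{B_z^r}G(z,w)\lambda(dw)\lesssim r^{\alpha-\nu},\qquad r\ge1.\tag{4}$$

For a fixed vertex $x$, the *intrinsic ball* $K_s=K_s^x$ is the closure of $\{z;\rho(x,z)\le s\}$. It is simple and connected, and $\varphi_x\varphi\ge0$ on $K_s$. Let $\mathcal F_s$ be generated by $K_s$ and the restriction of $\varphi$ to this set. For open $U\ni x$, the event $\{K_s\subset U\}$ is determined by the field in $U$, so that the strong Markov property of $\varphi$ applies to $K_s$. We quote this property together with Lupu's theorem on signs (cf. [13], and Section 2 of [7]).

LEMMA 2.1. *The free field has these properties:*

(i) *given $\mathcal F_s$, it is Gaussian with mean $\sum_wH_{K_s}(\cdot,w)\varphi_w$ and covariance $G_{K_s}$,*

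(ii) *given $|\varphi|$, the signs of the clusters are independent and symmetric.*

Part (ii) gives the two-point estimates that we need.

LEMMA 2.2. *Let $\Gamma$ be of type $(\alpha,\nu)$. Then for vertices $x\ne y$ and any $z\in\Gamma$:*

(i) $E[|\varphi_x\varphi_y|;x\leftrightarrow y]=G(x,y)\asymp P\{x\leftrightarrow y\}$,

(ii) $E[\varphi_x^2\varphi_z^2;x\leftrightarrow z]\lesssim G(x,z)$,

(iii) $E[|\varphi_x\varphi_y|^{-1};x\leftrightarrow y]\lesssim G(x,y)$.

PROOF. Let $U,U'$ be the standardized versions of $\varphi_x,\varphi_z$, and let $p\asymp G(x,z)$ be their correlation. By Lemma 2.1(ii), the conditional mean of $\operatorname{sgn}(UU')$ given $|\varphi|$ equals $1\{x\leftrightarrow z\}$. This gives the identity in (i) and the formula $P\{x\leftrightarrow z\}=\frac2\pi\arcsin p$. From the bivariate normal density we further get, for $p<1$,
$$P\big[x\leftrightarrow z\,\big|\,|U|,|U'|\big]=\tanh\frac{p|UU'|}{1-p^2}\le\frac{p|UU'|}{1-p^2}.$$
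This proves (ii) for $p\le\frac12$, the other case being trivial. For $z=y$, the conditional variance of $\varphi_y$ given all other vertex values is $1/\deg y$. Since the degrees and variances are bounded, we get $1-p^2\gtrsim1$, and (iii) follows. □

**3. Exploration and capacity.** Fix two vertices $x\ne y$, and put $T=\rho(x,y)$. The points of the finite set $L_s=\{z;\rho(x,z)=s\}$ are called the *tips* at time $s$. Every boundary point of $K_s$ is either a tip or a zero of $\varphi$. Outside a locally finite set of times, each tip lies in the interior of an edge and moves at unit speed into the complement of $K_s$. In particular,
$$\int_0^t\sum_{z\in L_s}f(z)\,ds=\int_{K_t}f\,d\lambda\tag{5}$$
for measurable $f\ge0$. Now define
$$h(z)=H_{K_s}(y,z),\qquad z\in L_s,\ s\ge0.$$
Thus, $h(z)$ is the harmonic measure of $z$ seen from $y$, at the moment when $z$ is reached. Note that $h=0$ on $L_s$ for $s>T$.

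We begin with a version of Hadamard's variational formula.

LEMMA 3.1. *Let $B$ be either $\Gamma$ or a finite union of closed edges. Then the function $q_y(K_s\cap B)$ is nondecreasing in $s$, and*
$$\frac d{ds}\,q_y(K_s\cap B)\ge\sum_{z\in L_s\cap B}h(z)^2\qquad\text{a.e.}$$
*In particular, we have for bounded $B$*
$$\int_{C_x\cap B}h^2\,d\lambda\le\operatorname{cap}(\bar C_x\cap B)\sup_{w\in B}G(y,w)^2.\tag{6}$$

PROOF. The monotonicity is clear from (1). Fix a nonexceptional time $s$, and put $A=K_s\cap B$ and $A'=K_{s+\varepsilon}\cap B$. For small $\varepsilon>0$, we obtain $A'$ from $A$ by attaching to every $z\in L_s\cap B$ an interval of length $\varepsilon$, with other endpoint $z_\varepsilon$. Only the points $z_\varepsilon$ contribute to (1).

The quantity $G_A(z_\varepsilon,z_\varepsilon)$ is the effective resistance from $z_\varepsilon$ to $A\cup\{\infty\}$, and so it equals $\varepsilon+O(\varepsilon^2)$. For distinct tips $z$ and $z'$, the motion from $z_\varepsilon$ reaches $z'_\varepsilon$ before $A$ with probability $O(\varepsilon)$, whence $G_A(z_\varepsilon,z'_\varepsilon)=O(\varepsilon^2)$. Finally, $H_{A'}(y,z_\varepsilon)\to H_A(y,z)$. The right derivative at $s$ is therefore $\sum_zH_A(y,z)^2$, and $H_A(y,z)\ge h(z)$ since $z\in A\subset K_s$.

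Relation (6) follows by integration, using (3) and (5). □

Next we introduce the exploration martingale
$$M_s=\operatorname{sgn}(\varphi_x)\,E[\varphi_y|\mathcal F_s],\qquad s\ge0.$$
Its basic properties are essentially known from [7, 14].

LEMMA 3.2. *The process $M$ is a continuous, nonnegative, $L^2$-bounded martingale, and a.s.:*

(i) $M_s=\sum_{z\in L_s}h(z)|\varphi_z|$ *for $s<T$, whereas $M_s=|\varphi_y|$ for $s\ge T$,*

(ii) $d\langle M\rangle_s\ge\sum_{z\in L_s}h(z)^2\,ds$.

PROOF. Lemma 2.1(i) gives $M_s=\sum_wH_{K_s}(y,w)|\varphi_w|$, which implies (i).

Every point of $K_{s+\varepsilon}$ lies within distance $\varepsilon$ of $K_s$. The motion started at such a point hits $K_s$ before moving a distance $\sqrt\varepsilon$ with probability $1-O(\sqrt\varepsilon)$, locally uniformly in $s$. Hence, $\sum_wH_{K_s}(y,w)f(w)$ is continuous in $s$ for every continuous $f$. Taking $f=|\varphi|$ and $f=G(\cdot,y)$, we see that $M_s$ and $q_y(K_s)$ are continuous.

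Since $E[\varphi_y^2|\mathcal F_s]=M_s^2+G(y,y)-q_y(K_s)$ is a martingale, we have $\langle M\rangle_s=q_y(K_s)-q_y(K_0)$, and (ii) follows from Lemma 3.1. □

To use (6) we need the expected capacity of a piece of the cluster. On graphs of type $(\alpha,\nu)$, a bound of the following order can be read off from the capacity tails in [8]. We give a direct proof.

LEMMA 3.3. *For any finite union $B$ of closed edges,*
$$E\operatorname{cap}(\bar C_x\cap B)\le2\big(\operatorname{cap}B/G(x,x)\big)^{1/2}.$$

PROOF. The variable $X=\int\varphi\,de_B$ is centered Gaussian with variance $c=\operatorname{cap}B$. Given $\mathcal F_s$, it is Gaussian with some mean $Y$ and with variance $c-q$, where $q=q_{e_B}(K_s)$. Here $\varphi_xY\ge0$, and $q\ge\operatorname{cap}(K_s\cap B)$ by (2). Writing $k=(2/\pi)^{1/2}$, we get
$$E|Y|=E[X\operatorname{sgn}\varphi_x]=k\,G(x,e_B)\,G(x,x)^{-1/2}\le k\,G(x,x)^{-1/2}.$$
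The inequality $E|X|\le E|Y|+E|X-Y|$ now gives
$$\sqrt c\le G(x,x)^{-1/2}+E\sqrt{c-q}\le G(x,x)^{-1/2}+\sqrt c-\frac{Eq}{2\sqrt c}.$$
It remains to let $s\to\infty$, noting that $K_s\cap B=\bar C_x\cap B$ for large $s$. □

**4. Distance and mass.** The next result requires no assumptions on $\Gamma$ beyond transience. Write $m(x,y)$ for the integral of $\varphi^2$ over $K^x_{\rho(x,y)}$.

THEOREM 4.1. *For any vertices $x\ne y$, let $p$ be the correlation of $\varphi_x$ and $\varphi_y$. Then*
$$E\Big[\exp\Big(\frac{\rho(x,y)^2}{16\,m(x,y)}\Big);\,x\leftrightarrow y\Big]\le(2p)^{1/4}.$$

PROOF. A nonnegative martingale stays at 0 once it gets there. Since $M_T=|\varphi_y|>0$ on $\{T<\infty\}$, we have $M>0$ on $[0,T]$ a.s. on this event. Put $A_t=\int_0^tM_s^{-2}d\langle M\rangle_s$. By Lemma 3.2(i) and Cauchy's inequality,
$$1\le\Big(M_s^{-2}\sum_{z\in L_s}h(z)^2\Big)^{1/2}\Big(\sum_{z\in L_s}\varphi_z^2\Big)^{1/2},\qquad s<T.$$
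Integrating over $[0,T]$ and using Cauchy's inequality again, along with (5) and Lemma 3.2(ii), we obtain
$$T^2\le A_T\,m(x,y)\qquad\text{a.s. on }\{T<\infty\}.\tag{7}$$

By Itô's formula, the process $M^{1/2}e^{A/8}$, stopped at the first time that $M\le1/n$, is a nonnegative local martingale. Hence, by optional sampling and Fatou's lemma,
$$E\big[|\varphi_y|^{1/2}e^{A_T/8};T<\infty\big]\le EM_0^{1/2}.$$
Here $M_0=|\varphi_x|G(x,y)/G(x,x)$ has the same distribution as $p|\varphi_y|$. Letting $Z$ be standard normal, we conclude that
$$\big(E[e^{A_T/16};T<\infty]\big)^2\le EM_0^{1/2}\,E|\varphi_y|^{-1/2}=p^{1/2}\,E|Z|^{1/2}\,E|Z|^{-1/2}=(2p)^{1/2},$$
where the last step holds by the reflection formula for the gamma function. Now combine with (7). □

On graphs of polynomial growth, this gives bounds that hold for many balls at once.

COROLLARY 4.2. *Let $\Gamma$ be of type $(\alpha,\nu)$, and fix a vertex $o$ and a $b>0$. Then there is a $c>0$ such that the following holds for $N\ge2$, outside an event of probability $O(N^{-b})$. Whenever $x\in B_o^N$ and $y\in C_x$ are vertices, and the set $K=K^x_{\rho(x,y)}$ lies in $B_x^r$ for some integer $r\le N$, we have:*

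(i) $\rho(x,y)\le c\,(\lambda K)^{1/2}\log N$,

(ii) $\rho(x,y)\le c\,r^\gamma\log N$.

PROOF. Only polynomially many triples $(x,y,r)$ are involved. By Theorem 4.1 and the Gaussian tail of the maximum of $|\varphi|$ on an edge, we may therefore assume that $\rho(x,y)^2\lesssim m(x,y)\log N$ for all of them, and that $\varphi^2\lesssim\log N$ on $B_o^{2N}$. This gives (i).

For $B=B_x^r$, the Gaussian variable $S=\int_B\varphi\,d\lambda$ has variance $\lesssim r^{2\alpha-\nu}=r^{4\gamma}$ by (4). Put $S'=\int_{B\cap C_x}|\varphi|\,d\lambda$. Given $|\varphi|$ and the signs of all other clusters, at least one of the two signs of $C_x$ makes $|S|\ge S'$. Hence, $P\{S'>u\}\le2P\{|S|>u\}$ by Lemma 2.1(ii), and we may also assume that $S'\lesssim r^{2\gamma}(\log N)^{1/2}$ for all $x$ and $r$. Then $m(x,y)\le S'\sup_B|\varphi|\lesssim r^{2\gamma}\log N$, and (ii) follows. □

**5. Upper bound in low dimensions.** We now bound the distance between two given vertices, without logarithmic factors and without confining their cluster. By Lemma 2.2(i), the formula
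$$Q(A)=E\big[|\varphi_x\varphi_y|;A,\,x\leftrightarrow y\big]/G(x,y)$$
defines a probability measure. The condition $3\nu<2\alpha$ below reduces to $d<6$ on $\mathbb Z^d$.

THEOREM 5.1. *Let $\Gamma$ be of type $(\alpha,\nu)$ with $3\nu<2\alpha$. Put $\beta=(\nu/\gamma)\wedge1$ if $\gamma\ne\nu$, and otherwise fix any $\beta\in(0,1)$. Then, uniformly for $a\geq1$ and vertices $x,y$ with $N=\operatorname{dist}(x,y)\ge1$:*

(i) $Q\{\rho(x,y)>aN^\gamma\}\lesssim a^{-\beta}$,

(ii) $P[\rho(x,y)>aN^\gamma\,|\,x\leftrightarrow y]\lesssim a^{-\beta/2}$,

(iii) $\int\rho(x,y)\,dQ\lesssim N^\gamma$ *when $\gamma<\nu$.*

PROOF. We have $M_\infty\ge0$, with $M_\infty=|\varphi_y|$ on $\{T<\infty\}$. Since $\varphi_x$ and $\{T>s\}$ are $\mathcal F_s$-measurable, Lemma 3.2(i) yields
$$G(x,y)\,Q\{T>s\}\le E\big[|\varphi_x|M_s;T>s\big]\le E\,|\varphi_x|\sum_{z\in L_s}h(z)|\varphi_z|.\tag{8}$$
We split the last sum according to the distance from $y$. Put $D_0=B_y^1$, and for $k\ge1$ let $D_k$ be the closure of $B_y^{2^k}\setminus B_y^{2^{k-1}}$. Each $D_k$ is a finite union of closed edges. By (5), the tips in $D_k$ contribute to the time integral of (8) at most
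$$I_k=E\,|\varphi_x|\int_{C_x\cap D_k}h\,|\varphi|\,d\lambda.$$

Write $r=2^k$. By (4), (6) and Lemma 3.3,
$$E\int_{C_x\cap D_k}h^2\,d\lambda\lesssim r^{-2\nu}r^{\nu/2}=r^{-3\nu/2}.$$
By Lemma 2.2(ii),
$$E\,\varphi_x^2\int_{C_x\cap D_k}\varphi^2\,d\lambda\lesssim\int_{D_k}G(x,z)\lambda(dz)\lesssim r^\alpha(r\vee N)^{-\nu}.$$
Indeed, for $r\le N/2$ the set $D_k$ is at distance at least $N/2$ from $x$, and for $r>N/2$ it lies in $B_x^{3r}$, so that (4) applies. Cauchy's inequality now gives
$$I_k\lesssim r^{\gamma-\nu/2}(r\vee N)^{-\nu/2}.$$
Since $\gamma-\nu/2=(2\alpha-3\nu)/4>0$, it follows that
$$\sum_{2^k\le N}I_k\lesssim N^{\gamma-\nu},\qquad I_k\lesssim2^{k(\gamma-\nu)}\quad\text{for }2^k>N.\tag{9}$$
If $\gamma<\nu$, the whole series is $\lesssim N^{\gamma-\nu}$. Integrating (8) and dividing by $G(x,y)\asymp N^{-\nu}$, we get (iii), and hence also (i) in this case.

For $\gamma\ge\nu$ we treat the distant tips separately. Fix $R=2^n\ge2N$, and let $\mu$ be the hitting distribution from $y$ on $\{w;\operatorname{dist}(y,w)=R\}$. Any path from $y$ to a point $z\notin B_y^R$ must first meet this sphere, and so $H_{K_s}(y,z)\le H_{K_s}(\mu,z)$. By Lemma 2.1(i), we get for every $s$
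$$E\,|\varphi_x|\sum_{z\in L_s\setminus B_y^R}h(z)|\varphi_z|\le E\,\varphi_x\sum_zH_{K_s}(\mu,z)\varphi_z=G(x,\mu)\lesssim R^{-\nu}.$$
Integrating (8) over $[0,t]$ therefore gives
$$N^{-\nu}\,t\,Q\{T>t\}\lesssim\sum_{k\le n}I_k+tR^{-\nu}.$$
Take $t=aN^\gamma$ and $R\asymp a^{1/\gamma}N$, and use (9). We obtain $Q\{T>t\}\lesssim a^{-\nu/\gamma}$ when $\gamma>\nu$, and $Q\{T>t\}\lesssim a^{-1}\log 2a$ when $\gamma=\nu$. This completes the proof of (i).

Finally, Cauchy's inequality and Lemma 2.2(iii) show that, for any event $A$,
$$P(A,\,x\leftrightarrow y)^2\le G(x,y)\,Q(A)\,E\big[|\varphi_x\varphi_y|^{-1};x\leftrightarrow y\big]\lesssim G(x,y)^2Q(A).$$
Thus, (ii) follows from (i) and Lemma 2.2(i). □

**6. Multiple crossings.** From now on $\Gamma\subset\mathbb R^d$ is the cable system of $\mathbb Z^d$ with $d=3,4$ or $5$, so that $\nu=d-2$. We write $|\cdot|$ for the Euclidean norm. For $z\in\mathbb Z^d$, put $\Lambda(z,r)=\Gamma\cap(z+[-r,r]^d)$. A path is said to be *open* if $\varphi\ne0$ along it. For $r\in\mathbb N$ and $r^{-1}\le\eta\le\frac12$, let $A(z,r,\eta)$ be the event that an open path joins $\Lambda(z,\eta r)$ to the boundary of $\Lambda(z,r)$. Cai and Ding [2] proved that the probability of a nonnegative path from the box of radius $n$ to the boundary of the concentric box of radius $N>n$ is of order $(n/N)^{(d-2)/2}$. By symmetry, it follows that
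$$PA(z,r,\eta)\lesssim\eta^{\nu/2}.\tag{10}$$

We need a joint version for cubes of different sizes.

LEMMA 6.1. *Let the cubes $\Lambda(z_i,4r_i)$, $i\le k$, be disjoint and such that*
$$\sum_{j\ne i}(r_ir_j)^{\nu/2}|z_i-z_j|^{-\nu}\le1,\qquad i\le k.\tag{11}$$
*Then for $\max_ir_i^{-1}\le\eta\le\frac12$,*
$$P\bigcap_{i\le k}A(z_i,r_i,\eta)\le(C\eta^\theta)^k,$$
*where $C,\theta>0$ depend only on $d$.*

PROOF. Write $A_i=A(z_i,r_i,\eta)$, regarded as a set of functions. By the Markov property, $\varphi=\xi+\sum_i\psi_i$ with independent terms, where $\psi_i$ is a free field with zero boundary values in $\Lambda(z_i,4r_i)$, and $\xi$ is harmonic in the interior of each of those cubes. Let $V_i$ be the set of vertices in $\Lambda(z_i,2r_i)$, and put
$$W_i=r_i^{-2}\sum_{u\in V_i}\xi_u^2.$$

For $u\in V_i$ and $v\in V_j$, we have $E\xi_u\xi_v\lesssim r_i^{-\nu}$ when $i=j$, and $E\xi_u\xi_v=G(u,v)\lesssim|z_i-z_j|^{-\nu}$ otherwise. Consider the covariance matrix of the variables $\xi_u/r_i$, $u\in V_i$, $i\le k$. Its trace is $\lesssim k$. Its diagonal blocks have norms $\lesssim1$, and the other blocks have norms $\lesssim(r_ir_j)^{\nu/2}|z_i-z_j|^{-\nu}$. By (11) and Schur's test, the whole matrix has norm $\lesssim1$. Diagonalizing, we get for some constants $c_1,c_2>0$
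$$E\exp\Big(c_1\sum_iW_i\Big)\le e^{c_2k}.\tag{12}$$

Choose $\chi_i$ equal to 1 on $\Lambda(z_i,r_i)$, vanishing outside the interior of $\Lambda(z_i,2r_i)$, and varying by at most $1/r_i$ along each edge. Let $f_i$ be linear on the edges and equal to $\chi_i\xi$ at the vertices. Then $\varphi=\psi_i+f_i$ on $\Lambda(z_i,r_i)$. Summation by parts and the harmonicity of $\xi$ give
$$\mathcal E(f_i)=\sum_{\{u,v\}}\xi_u\xi_v\big(\chi_i(u)-\chi_i(v)\big)^2\lesssim W_i,$$
where the sum extends over all edges. Put $p_i=P\{\psi_i\in A_i\}$. The Cameron–Martin formula and Cauchy's inequality, used in both directions, yield
$$p_i^2\,e^{-\mathcal E(f_i)}\le P[A_i|\xi]\le p_i^{1/2}e^{\mathcal E(f_i)/2}.$$

Taking expectations in the first inequality and using (10), Jensen's inequality and $EW_i\lesssim1$, we get $p_i\lesssim\eta^{\nu/4}$. Since also $P[A_i|\xi]\le1$, the second inequality shows that
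$$P[A_i|\xi]\le\big(c_3\eta^{\nu/8}e^{c_3W_i}\big)^\tau,\qquad\tau\in(0,1],$$
for some constant $c_3$. The events $A_i$ are conditionally independent given $\xi$. Choosing $\tau$ with $c_3\tau\le c_1$, we may multiply over $i$ and apply (12). □

**7. Lower bound and conclusions.** Here we show that, with high probability, no open path is nearly straight on many scales. The subdivision into arcs is adapted from [1].

THEOREM 7.1. *For $d=3,4,5$ and any $b>0$, there is a $\delta>0$ such that, outside an event of probability $O(N^{-b})$, every open path starting in $[-N,N]^d$ and reaching Euclidean distance $N$ from its starting point has length at least $N^{1+\delta}$.*

PROOF. Fix a large integer $m$, to be chosen in terms of $b$ and $d$, and put $L=m^8$ and $\ell_j=NL^{-j}$. Let $n$ be the largest integer with $\ell_n\ge1$.

Given a path as stated, stop it when it first reaches distance $\ell_0$ from its starting point, and call the result the arc of level 0. An arc of level $j<n$ is cut at the successive times when it has moved a distance $\ell_{j+1}$ from the previous cutting point. The complete pieces are arcs of level $j+1$, called its *children*, and any remainder is discarded. Thus, an arc of level $j$ stays within distance $\ell_j$ of its starting point, and its endpoints are exactly $\ell_j$ apart. It has at least $L$ children, and we call it *straight* if it has exactly $L$.

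Suppose that every arc of level $n$ has at least $n/2$ ancestors that are not straight. Let the initial arc have mass 1, and let every arc share its mass equally among its children. Then each arc of level $n$ gets mass at most $L^{-n}(1+L^{-1})^{-n/2}$. Since each has length at least $\ell_n$, the whole path has length at least
$$N(1+L^{-1})^{n/2}\ge N^{1+\delta},$$
for some $\delta=\delta(m)>0$ and all large $N$. It is therefore enough to bound the probability that there is a nested chain of open arcs of levels $0,\dots,n-1$, of which at least $n/2$ are straight.

The *code* of such a chain consists of the set $J$ of straight levels, together with the endpoints of the arc at each level $j$, rounded to the nearest points $a_j,a_j'$ of $\ell_{j+1}\mathbb Z^d$. Given the earlier ones, each of these points has $O(L^{2d})$ possible values. For large $m$ there are then at most $L^{5dn}$ codes.

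Fix a code that arises from some chain, and let $j\in J$. For any point on the arc of level $j$, the distances to the two endpoints add up to at most $(L+3)\ell_{j+1}$. The arc therefore stays within $2\ell_j/m^4$ of the line through its endpoints, and by continuity it passes within that distance of every point of its chord. Divide the segment $[a_j,a_j']$ into $m$ equal parts, and round the $m+1$ division points to $\mathbb Z^d$. Since $\ell_j\ge m^8$, we see that for large $m$ the resulting points are at least $\ell_j/2m$ apart, and that the arc passes within $3\ell_j/m^4$ of each of them. Discard the point closest to $a_{j+1}$, or an arbitrary one if $j=n-1$, and call the remaining $m$ points the *centers* of level $j$.

Give these centers the radius $r_j=\lceil\ell_j/m^3\rceil$, and put $\eta=3/m$. The centers and radii depend only on the code. Since the arc of level $j$ has diameter at least $\ell_j$, the event $A(z,r_j,\eta)$ occurs for every center $z$ of that level.

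All centers of levels $j'>j$ lie within $2\ell_{j+1}$ of $a_{j+1}$. Hence, distinct centers $z,z'$ of levels $j\le j'$ satisfy $|z-z'|\ge\ell_j/5m$, and so
$$(r_jr_{j'})^{\nu/2}|z-z'|^{-\nu}\lesssim m^{-2\nu}L^{-(j'-j)\nu/2}.$$
As there are at most $m$ centers per level and $\nu\ge1$, the sums in (11) are $O(1/m)$. For large $m$ the cubes $\Lambda(z,4r_j)$ are also disjoint, and Lemma 6.1 applies with $k\ge mn/2$ and $C\eta^\theta\le\frac14$. Summing over the codes, we find that the probability in question is at most $(m^{40d}2^{-m})^n$. For large enough $m$ this is at most $L^{-bn}\lesssim N^{-b}$. □

We may now collect our results for the lattice. Write $S_N$ for the set of vertices at graph distance $N$ from 0.

THEOREM 7.2. *For $d=3,4,5$, there exist some constants $\delta,c>0$ such that, uniformly for $y\ne0$, $a\ge1$ and $N,t\ge2$:*

(i) $P\big[|y|^{1+\delta}\le\rho(0,y)\le a|y|^{(d+2)/4}\,\big|\,0\leftrightarrow y\big]=1-O(a^{-2/5}+|y|^{-1})$,

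(ii) $P\big[N^{1+\delta}\le\rho(0,S_N)\le cN^{(d+2)/4}\log N\,\big|\,0\leftrightarrow S_N\big]=1-O(N^{-1})$,

(iii) $P\{\rho(0,y)>t\text{ for some vertex }y\in C_0\}\lesssim(t/\log t)^{-2(d-2)/(d+2)}$.

PROOF. By Lemma 2.2(i), the conditioning events in (i) and (ii) have probabilities at least of order $|y|^{2-d}$ and $N^{2-d}$, respectively. Both lower bounds therefore follow from Theorem 7.1 with $b=d-1$, after a reduction of $\delta$ to allow for the change of norm.

The upper bound in (i) is Theorem 5.1(ii), where $\beta=4/5$ for $d=3$ and $\beta=1$ for $d=4,5$. For (ii), choose $y\in S_N$ with $\rho(0,y)=\rho(0,S_N)$. Then $K^0_{\rho(0,y)}\subset B_0^N$, and we may apply Corollary 4.2(ii) with $b=d-1$.

To prove (iii), we may take $t$ to be large. Put $N=\lfloor\varepsilon(t/\log t)^{1/\gamma}\rfloor$. If $\varepsilon>0$ is small enough, the same corollary shows that, outside an event of probability $O(N^{1-d})$, the inclusion $C_0\subset B_0^N$ implies $\rho(0,y)\le t$ for all vertices $y\in C_0$. By (10) the inclusion fails with probability $\lesssim N^{-\nu/2}$, and it remains to note that $\nu/2\gamma=2(d-2)/(d+2)$. □
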